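\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{thmB}{Theorem~B}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title{Zeros and unique factorization of solutions of $p$-adic differential equations with Frobenius structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The logarithmic growth of a solution of a $p$-adic differential equation counts its zeros near the boundary of the disc of convergence. We determine how the zeros of different solutions can coincide when the equations have Frobenius structures. The solutions of all such equations form a unique factorization domain, in which divisibility is the same as for analytic functions. Distinct primes have only finitely many common zeros, and almost all zeros of a prime are simple. These are $p$-adic counterparts of conjectures of Shapiro and Jossen. As an application, a non-constant $p$-adic period map has finite fibres on the whole open disc, unless its image lies in a rational curve.
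\end{abstract}

\tableofcontents

\section{Introduction}

Let $y\neq 0$ be a power series over $\mathbb{Q}_p$ which solves
\[
Dy=y^{(n)}+a_{n-1}y^{(n-1)}+\dots+a_0y=0,
\]
where the $a_i$ are bounded analytic functions on $|x|<1$. Suppose that $D$ has a Frobenius structure, as Picard--Fuchs equations with good reduction do. Then $y$ converges for $|x|<1$. Either $y$ is bounded and has finitely many zeros, or $y$ is unbounded and has infinitely many zeros, which tend to the boundary. The simplest unbounded solution is $\log(1+x)$, which vanishes at $\zeta-1$ for $\zeta\in\mu_{p^\infty}$. In other examples the zeros are the torsion points of a formal group, or quasi-canonical lifts of a supersingular elliptic curve.

Dwork \cite{Dwo} measured the behavior of $y$ at the boundary by its logarithmic growth (log-growth), the infimum of the $\lambda$ such that $\sup_{|x|=\rho}|y(x)|=O((\log(1/\rho))^{-\lambda})$. By Jensen's formula, this number is the asymptotic density of the zeros of $y$. The density is now well understood.

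\begin{itemize}
\item Chiarellotto and Tsuzuki \cite{CT,CT2} conjectured that it is rational and is governed by Frobenius slopes. They proved this in rank two and at the generic point.
\item Ohkubo \cite{Ohk} proved the rationality in general, extending the estimates of Nakagawa \cite{Nak} for Frobenius equations. He then proved the whole conjecture in \cite{Ohk2}.
\item Tsuzuki \cite{Tsu} used this theory in his work on the minimal slope conjecture for $F$-isocrystals.
\end{itemize}

In this paper we pass from the number of zeros to the zeros themselves. If two solutions, possibly of different equations, have infinitely many common zeros, do they have a common factor? If one solution vanishes at all zeros of another, is the quotient again a solution? Can a solution have infinitely many multiple zeros without having a multiple factor?

Over $\mathbb{C}$ these are classical questions. Ritt proved a factorization theorem and a quotient theorem for exponential sums \cite{Rit1,Rit2}. Shapiro \cite{Sha} conjectured in 1958 that two exponential sums with infinitely many common zeros have a common factor. His conjecture is open, although it follows from Schanuel's conjecture \cite{DMT,DE}. Jossen formulated analogous conjectures for $E$-functions; see \cite{FR}.

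The $p$-adic results that we know of concern logarithms of commutative groups. Two one-dimensional formal groups with infinitely many common torsion points are equal (Berger \cite{Ber}). There are Manin--Mumford theorems for formal tori and some other formal groups (Hida \cite{Hid}, Serban \cite{Ser1,Ser2}). The abelian integrals of the first kind on a curve of genus at least two have finitely many common zeros (Raynaud \cite{Ray}; see also Coleman \cite{Col}).

We answer the three questions for all equations with Frobenius structures. Let $\R$ be the Robba ring and $\E^\dagger$ its subfield of bounded elements. Let $\cS\subset\R$ be the ring of all solutions of all linear differential equations over $\E^\dagger$ with Frobenius structures. It contains every $y$ as above, and its units are its non-zero bounded elements.

\begin{mthm}[Theorem~\ref{thm:main}]
The ring $\cS$ is a unique factorization domain. Divisibility and greatest common divisors in $\cS$ are the same as in $\R$. An irreducible element has infinitely many zeros, and all but finitely many of them are simple. Two non-associate irreducible elements have only finitely many common zeros.
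\end{mthm}

In particular, an irreducible solution is determined up to a bounded factor by any infinite set of its zeros, however sparse. The main ingredient is a statement on unlikely intersections (Theorem~\ref{thm:codim}), of which the following is a geometric form.

\begin{thmB}[a case of Theorem~\ref{thm:period}]
Let $y_1,\dots,y_n$ be a basis of solutions of $Dy=0$, and let $X\subset\mathbb{A}^n$ be the Zariski closure of the image of $(y_1,\dots,y_n)$. Let $Z\subset X$ be a closed subvariety of codimension at least two, defined over $\overline{\mathbb{Q}}_p$. Then only finitely many $\alpha\in\overline{\mathbb{Q}}_p$ with $|\alpha|<1$ satisfy $(y_1(\alpha),\dots,y_n(\alpha))\in Z$.
\end{thmB}

The same holds for period maps to flag varieties. Logarithmic growth alone is not enough for such results: in \S~\ref{sec:ex} we show that Theorem~\ref{thm:codim} fails for solvable equations without Frobenius structures. Our finiteness statements are not effective.

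\subsection*{Strategy of proof}

Let $R$ be the $\E^\dagger$-algebra generated by the solutions of $Dy=0$ and their derivatives, and let $d$ be its dimension. The polynomials of degree at most $N$ in the generators form a subspace $R_N$ of dimension about $N^d$. Suppose that an ideal of height two vanishes at an infinite sequence of points $\alpha_k$. As in Siegel's method, we impose vanishing to order $m$ at the $\alpha_k$. This costs $O(mN^{d-2})$ linear conditions over $\E^\dagger$. So we may take $m$ much larger than $N$ and still keep half of $R_N$.

On the other hand, the conjugates of a zero are zeros, and the valuation of $\mathbb{Q}_p$ is discrete. Hence one zero of order $m$ forces $\log\sup_{|x|=\rho}|f(x)|$ to increase by a fixed multiple of $m$ in a single Frobenius step $\rho\mapsto\rho^{1/p}$. Comparing these two radii is also the basic move in \cite{CT,Nak,Ohk}. The Frobenius slopes of $R_N$ are $O(N)$, so one expects $m=O(N)$, which would be a contradiction.

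The difficulty is that log-growth controls only the average over many steps, while the $\alpha_k$ may be very sparse. In \S~\ref{sec:mult} we prove an estimate for a single step, which applies to large subspaces of $R_N$ instead of individual elements. We take limits of Gauss norms along the sequence and apply a determinant inequality of ``Newton above Hodge'' type. Completing for the limit norm can lower the dimension, and we control this loss by a Harder--Narasimhan filtration, in the spirit of Faltings and W\"ustholz \cite{FW}. Theorem~\ref{thm:codim} follows in \S~\ref{sec:codim}. In \S~\ref{sec:PV} we combine it with differential Galois theory to obtain the Main Theorem.

\section{Summary of notation}

\subsection{Coefficients and rings of functions}

\begin{itemize}
\item[$K$:] a complete discrete valuation field of characteristic $0$, with perfect residue field of characteristic $p$.
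\item[$v$:] the valuation of an algebraic closure $\Kb$, normalized by $v(K^\times)=\mathbb{Z}$.
\item[$K\{x\}$:] the ring of power series over $K$ converging on $|x|<1$. Its subring of bounded series is $K[\![x]\!]_0$.
\item[$\R$:] the Robba ring, i.e., the ring of series $\sum_{i\in\mathbb{Z}}a_ix^i$ over $K$ which converge on $0<v(x)\le r_0$ for some $r_0>0$.
\item[$w_r$:] the Gauss valuation $w_r(\sum a_ix^i)=\min_i\{v(a_i)+ri\}$. For a given element of $\R$, it is defined for all small $r>0$.
\item[$F$:] the field $\E^\dagger\subset\R$ of series with bounded coefficients. It is henselian for the discrete valuation $w_0$, and $w_r(a)\to w_0(a)$ as $r\downarrow 0$ for $a\in F$.
\item[$\E$:] the completion of $F$ for $w_0$.
\item[$\sigma$:] an automorphism of $K$ lifting the $q$-power Frobenius, where $q$ is a power of $p$. We extend it to $\R$, $F$ and $\E$ by $\sigma(x)=x^q$. Thus $w_r(\sigma f)=w_{qr}(f)$.
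\item[$\partial$:] the derivation $x\,d/dx$. It satisfies $\partial\sigma=q\sigma\partial$.
\end{itemize}

\subsection{Zeros}

A zero of $f\in\R$ means a zero $\alpha\in\Kb$ in an annulus $0<v(\alpha)\le r_0$ on which $f$ converges. If $f\neq0$, changing $r_0$ affects only finitely many zeros. So statements about all but finitely many zeros make sense, and for $f\in K\{x\}$ they have their usual meaning on the disc. We use the following standard facts (\cite{Laz}, \cite[Chapters 8 and 15]{pde}).

\begin{itemize}
\item[(Z1)] Every finitely generated ideal of the domain $\R$ is principal. A non-zero $f\in\R$ is a unit if and only if $f\in F$, if and only if $f$ has finitely many zeros.
\item[(Z2)] For $f\ne0$, the function $r\mapsto w_r(f)$ is concave and piecewise affine. Its slope drops at $r$ by the number of zeros of valuation $r$, counted with multiplicity.
\end{itemize}

\subsection{$\sigma$-modules}\label{subsec:sigma}

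A $\sigma$-module over $F$ or $\E$ is a finite dimensional vector space with a $\sigma$-semilinear endomorphism, also written $\sigma$, which takes bases to bases. Its $\sigma$-stable subspaces and the quotients by them are again $\sigma$-modules. A $(\sigma,\nabla)$-module has in addition an action of $\partial$ satisfying the Leibniz rule and $\partial\sigma=q\sigma\partial$.

The slopes of a $\sigma$-module are its Frobenius slopes over $\E$, normalized so that $\sigma(e)=ae$ has slope $w_0(a)$. The slopes of a subquotient are among those of the module. The slopes of a tensor product are the pairwise sums of the slopes. The sum of all the slopes, with multiplicities, is $w_0(\det A)$, where $A$ is the matrix of $\sigma$ in any basis (\cite[\S~14.4]{pde}).

Since $\R=\bigoplus_{0\le i<q}x^i\sigma(\R)$ and $F=\bigoplus_{0\le i<q}x^i\sigma(F)$, the map $\sigma$ preserves $F$-linear independence in $\R$. Hence every finite dimensional $\sigma$-stable $F$-subspace of $\R$ is a $\sigma$-module.

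\section{The ring of solutions and main theorem}

\subsection{The ring of solutions}

\begin{dfn}
A \emph{stable subspace} of $\R$ is a finite dimensional $F$-subspace which is preserved by $\partial$ and by $\sigma^h$ for some $h\ge1$. We denote by $\cS$ the union of all stable subspaces. An \emph{admissible algebra} is an $F$-subalgebra of $\R$ generated by a stable subspace.
\end{dfn}

Sums and products of stable subspaces are stable. So $\cS$ is an $F$-algebra preserved by $\partial$, and $\cS^\times=F^\times$ by (Z1). When finitely many stable subspaces are under consideration, we replace $(\sigma,q)$ by $(\sigma^h,q^h)$ and assume $h=1$.

\begin{lem}\label{lem:sol}
An element of $\R$ belongs to $\cS$ if and only if it lies in the image of a solution, i.e., a horizontal $F$-linear map $M\to\R$, of some $(\sigma^h,\nabla)$-module $M$ over $F$.
\end{lem}
\begin{proof}
A stable subspace is such a module, and its inclusion is a solution. Conversely, let $M$ be given, with $h=1$. Its solutions form a finite dimensional $K$-vector space. So the sum $W$ of their images is finite dimensional over $F$, and it is preserved by $\partial$. If $s$ is a solution, so is the $F$-linear map $s'$ defined by $s'(\sigma m)=\sigma(s(m))$. Hence $\sigma(W)\subset W$.
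\end{proof}

The existence of a Frobenius structure does not depend on the choice of the lift $\sigma(x)$ of $x^q$ (\cite[\S~17.3]{pde}). So nothing is lost by our choice $\sigma(x)=x^q$.

\subsection{Main theorem}

\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(i)] If $f,g\in\cS$, $g\neq0$ and $f/g\in\R$, then $f/g\in\cS$.
\item[(ii)] For $f,g\in\cS$, there exists $h\in\cS$ such that $f\R+g\R=h\R$.
\item[(iii)] The ring $\cS$ is a unique factorization domain.
\item[(iv)] An irreducible element of $\cS$ has infinitely many zeros, and all but finitely many of them are simple. Two non-associate irreducible elements have only finitely many common zeros.
\end{enumerate}
\end{thm}

We will deduce this from the following theorem.

\begin{thm}\label{thm:codim}
Let $R$ be an admissible algebra and $I\subset R$ an ideal of height at least two. Then $I\R=\R$. Equivalently, generators of $I$ have only finitely many common zeros.
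\end{thm}

\section{Frobenius slopes and multiplicity of zeros}\label{sec:mult}

This section is devoted to the following estimate, in which the derivation plays no role.

\begin{thm}\label{thm:mult}
Let $W\subset\R$ be a finite dimensional $\sigma$-stable $F$-subspace whose slopes are at most $\lambda$, where $\lambda\ge 0$. Let $\alpha_k\in\Kb$ be a sequence with $0<v(\alpha_k)\to0$, and let $m\ge1$. Let $J\subset W$ be an $F$-subspace such that each $f\in J$ vanishes to order at least $m$ at $\alpha_k$ for all large $k$. Then
\[
(1-q^{-1})\,m\dim_FJ\le\lambda\dim_FW.
\]
\end{thm}

\subsection{Valued $\sigma$-modules}

A \emph{valuation} on a vector space $V$ over $F$ or $\E$ is a map $\nu:V\to\mathbb{R}\cup\{\infty\}$ such that
\[
\nu^{-1}(\infty)=\{0\},\qquad \nu(af)=w_0(a)+\nu(f),\qquad \nu(f+g)\ge\min\{\nu(f),\nu(g)\}.
\]

\begin{lem}\label{lem:complete}
Let $\lambda\ge0$ and $\mu>0$. Let $U$ be a $\sigma$-module over $\E$ with slopes at most $\lambda$, and $\nu$ a valuation on $U$ such that $\nu\circ\sigma\ge\nu$. If $\nu\circ\sigma\ge\nu+\mu$ on a subspace $U'$, then $\mu\dim U'\le\lambda\dim U$.
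\end{lem}
\begin{proof}
Since $\E$ is complete and discretely valued, $U$ has an orthogonal basis $e_1,\dots,e_n$ whose first $n'$ members form a basis of $U'$. Write $\sigma e_j=\sum_ia_{ij}e_i$. By orthogonality,
\[
w_0(a_{ij})+\nu(e_i)\ge\nu(\sigma e_j)\ge
\begin{cases}
\nu(e_j)+\mu&\text{if }j\le n',\\
\nu(e_j)&\text{if }j>n'.
\end{cases}
\]
Hence every term in the expansion of $\det(a_{ij})$ has valuation at least $n'\mu$. The valuation of the determinant is the sum of the slopes, which is at most $n\lambda$.
\end{proof}

We need the same statement over $F$. It does not follow at once, because the completion of a valued $F$-vector space can have smaller dimension.

\begin{prop}\label{prop:valued}
Let $\lambda\ge0$ and $\mu>0$. Let $V$ be a $\sigma$-module over $F$ with slopes at most $\lambda$, and $\nu$ a valuation on $V$ such that $\nu\circ\sigma\ge\nu$. If $\nu\circ\sigma\ge\nu+\mu$ on a subspace $J$, then $\mu\dim_FJ\le\lambda\dim_FV$.
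\end{prop}
\begin{proof}
Let $\widehat V\supset V$ be the completion for $\nu$. It is a valued $\E$-vector space, and $\sigma$ extends to it by continuity. The image of $\E\otimes_FV\to\widehat V$ is dense and finite dimensional, hence equal to $\widehat V$. Thus $\widehat V$ is a $\sigma$-module over $\E$ with slopes at most $\lambda$. The closure $\widehat J$ of $J$ is an $\E$-subspace, and both inequalities for $\nu\circ\sigma$ persist by continuity. By Lemma~\ref{lem:complete},
\begin{equation}\label{eq:sub}
\mu\dim(\widehat J\cap U)\le\lambda\dim U\quad\text{for every $\sigma$-stable $\E$-subspace }U\subset\widehat V.
\end{equation}

For an $\E$-subspace $U\subset\widehat V$, put $h(U):=\dim_F(U\cap V)$. We have
\begin{equation}\label{eq:super}
h(U+U')+h(U\cap U')\ge h(U)+h(U').
\end{equation}
The span $\E\sigma(U)$ has the same dimension as $U$. Moreover $h(\E\sigma(U))\ge h(U)$, since $\sigma$ preserves linear independence in $V$.

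We construct $\sigma$-stable subspaces $0=U_0\subsetneq\dots\subsetneq U_l=\widehat V$. Given $U_{i-1}\neq\widehat V$, let $\delta_i\ge0$ be the least number such that
\begin{equation}\label{eq:delta}
h(U)-h(U_{i-1})\le\delta_i\dim(U/U_{i-1})\quad\text{for all }U\supset U_{i-1}.
\end{equation}
By (\ref{eq:super}), the subspaces for which equality holds are closed under sums. Let $U_i\supsetneq U_{i-1}$ be the largest of them. Equality also holds for $\E\sigma(U_i)$, so $U_i$ is $\sigma$-stable. The maximality of $U_i$ gives $\delta_i>\delta_{i+1}$ for $i<l$. We put $\delta_{l+1}:=0$.

For any subspace $U$, (\ref{eq:super}) and (\ref{eq:delta}) give
\begin{align*}
h(U\cap U_i)-h(U\cap U_{i-1})&\le h((U\cap U_i)+U_{i-1})-h(U_{i-1})\\
&\le\delta_i\bigl(\dim(U\cap U_i)-\dim(U\cap U_{i-1})\bigr).
\end{align*}
Summing over $i$, we obtain
\[
h(U)\le\sum_{i=1}^l(\delta_i-\delta_{i+1})\dim(U\cap U_i),
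\]
with equality for $U=\widehat V$. The coefficients $\delta_i-\delta_{i+1}$ are non-negative. Taking $U=\widehat J$ and using (\ref{eq:sub}), we conclude that
\[
\mu\dim_FJ\le\mu\,h(\widehat J)\le\lambda\sum_{i=1}^l(\delta_i-\delta_{i+1})\dim U_i=\lambda\dim_FV.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mult}}

The next lemma is where the discreteness of the valuation of $K$ is essential.

\begin{lem}\label{lem:jensen}
Let $f\in\R$ be non-zero. There exist $r_0>0$ and $n_0\in\mathbb{Z}$ with the following property. If $\alpha\in\Kb$ has valuation $s\in(0,r_0)$ and $f$ vanishes to order at least $m\ge0$ at $\alpha$, then
\[
w_s(f)-w_{s/q}(f)\ge(1-q^{-1})(m+n_0s).
\]
\end{lem}
\begin{proof}
Let $f$ converge on $0<v(x)\le r_0$, and let $n_0$ be the slope of $r\mapsto w_r(f)$ just to the left of $r_0$. Put $d:=[K(\alpha):K]$. The $d$ conjugates of $\alpha$ have valuation $s$, and $f$ vanishes to order at least $m$ at each of them. By (Z2), the slope of $r\mapsto w_r(f)$ is at least $md+n_0$ on $(0,s)$. Finally, $ds=v(N_{K(\alpha)/K}(\alpha))$ is a positive integer, so $ds\ge1$.
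\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Put $r_k:=v(\alpha_k)/q$ and $\mu:=(1-q^{-1})m$. Fix a non-principal ultrafilter on the set of indices $k$, and write $\lim$ for the limit along it in $[-\infty,\infty]$. For $f,g\in W$ with $g\neq0$, define
\[
\nu_g(f):=\lim\,\bigl(w_{r_k}(f)-w_{r_k}(g)\bigr).
\]
The function $\nu_g$ is ultrametric, and $\nu_g(af)=w_0(a)+\nu_g(f)$ for $a\in F^\times$. Since $w_{r_k}(\sigma f)=w_{qr_k}(f)$, Lemma~\ref{lem:jensen} gives
\begin{equation}\label{eq:step}
\nu_g(\sigma f)\ge\nu_g(f)\quad(f\in W),\qquad\nu_g(\sigma f)\ge\nu_g(f)+\mu\quad(f\in J).
\end{equation}
Hence $W(g):=\{f\in W;\ \nu_g(f)>-\infty\}$ is a $\sigma$-stable $F$-subspace containing $g$.

For non-zero $f$ and $g$, we have $\nu_g(f)=-\nu_f(g)$, and $f\in W(g)$ if and only if $W(f)\subset W(g)$. So the spaces $W(g)$ are totally ordered by inclusion, and $W(f)\subsetneq W(g)$ if and only if $\nu_g(f)=\infty$. Together with $0$, they form a filtration $0=W_0\subsetneq\dots\subsetneq W_t=W$. If $W_j=W(g)$, then $W_{j-1}=\{f\in W;\ \nu_g(f)=\infty\}$.

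Thus $\nu_g$ induces a valuation on the $\sigma$-module $W_j/W_{j-1}$, whose slopes are at most $\lambda$. By (\ref{eq:step}) and Proposition~\ref{prop:valued},
\[
\mu\dim_F\frac{J\cap W_j}{J\cap W_{j-1}}\le\lambda\dim_F\frac{W_j}{W_{j-1}}.
\]
The theorem follows by summing over $j$.
\end{proof}

\section{Proof of Theorem~\ref{thm:codim}}\label{sec:codim}

Let $W$ be a stable subspace which contains $1$ and generates $R$. Let $\lambda\ge0$ be an upper bound for its slopes. For $N\ge1$, let $R_N$ be the $F$-span of the products of $N$ elements of $W$. This is a stable subspace and a quotient of $W^{\otimes N}$, so its slopes are at most $N\lambda$.

Let $d$ be the Krull dimension of the domain $R$. Then $W$ contains $d$ elements which are algebraically independent over $F$, and $R/I$ has Krull dimension at most $d-2$. Therefore there exists a constant $C$ such that
\begin{equation}\label{eq:hilb}
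\dim_FR_N\ge N^d/d!,\qquad\dim_FR_N/(I\cap R_N)\le CN^{d-2}\qquad(N\ge1).
\end{equation}

For $m\ge0$, put
\[
J_{N,m}:=\{f\in R_N;\ \partial^jf\in I\text{ for all }0\le j<m\}.
\]
By the Leibniz rule, this is an $F$-subspace, and the map
\[
J_{N,m}\to R_N/(I\cap R_N),\qquad f\mapsto\partial^mf
\]
is $F$-linear. Its kernel is $J_{N,m+1}$. Hence $J_{N,m}$ has codimension at most $CmN^{d-2}$ in $R_N$. Fix an integer $\kappa>2\lambda/(1-q^{-1})$. By (\ref{eq:hilb}), we can choose $N$ so large that
\[
\dim_FJ_{N,\kappa N}\ge\tfrac12\dim_FR_N.
\]

Suppose that $I\R\ne\R$. By (Z1), the ideal $I\R$ is generated by one element, which has infinitely many zeros. So there is a sequence $\alpha_k$ with $0<v(\alpha_k)\to0$ such that each element of $I$ vanishes at $\alpha_k$ for all large $k$. Each element of $J_{N,\kappa N}$ then vanishes to order at least $\kappa N$ at $\alpha_k$ for all large $k$. Theorem~\ref{thm:mult} gives
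\[
(1-q^{-1})\,\kappa N\cdot\tfrac12\dim_FR_N\le N\lambda\dim_FR_N.
\]
This contradicts the choice of $\kappa$. \qed

\section{Picard--Vessiot rings and factorization}\label{sec:PV}

We use the following facts from \cite[Chapter~1]{vdPS}. Let $E$ be a differential field with field of constants $\Kb$. Consider a differential field extension of $E$ with the same constants, which contains a fundamental matrix of a linear system over $E$. The entries of this matrix and the inverse of its determinant generate a Picard--Vessiot ring $P$ over $E$. The scheme $\Spec P$ is a torsor under $G_E$, where $G$ is the differential Galois group, a linear algebraic group over $\Kb$. In particular, $P$ is smooth over $E$ and has no $G$-stable ideals other than $0$ and $P$. The group $G$ is connected if and only if $E$ is algebraically closed in $\Frac P$. An inclusion of Picard--Vessiot rings induces a surjection of Galois groups.

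\subsection{Full algebras}

Let $F'/F$ be a finite unramified Galois extension. Then $\R':=\R\otimes_FF'$ is a Robba ring over a finite extension $K'$ of $K$, in a suitable variable, and $F'$ is its subfield of bounded elements. The operators $\partial$ and $\sigma$ extend to the polynomial ring $\R'[\log x]$, with $\partial(\log x)=1$ and $\sigma(\log x)=q\log x$. The $p$-adic local monodromy theorem of Andr\'e, Kedlaya and Mebkhout says that any $(\sigma,\nabla)$-module over $F$ has a basis of horizontal sections over $\R'[\log x]$ for some such $F'$ (\cite[6.12, 6.13]{Ann}).

We put $E:=F'\otimes_{K'}\Kb$, and fix an algebraic closure $\Fb$ of $F$ containing $E$. The ring $\R\otimes_FE[\log x]$ is a domain whose fraction field has field of constants $\Kb$. By (Z1) over finite extensions of $K'$, its group of units is $E^\times$.

\begin{dfn}
An admissible algebra $R$ is \emph{full} if $R\otimes_FE[\log x]$ is a Picard--Vessiot ring over $E$ for some $F'$. The same then holds for every larger $F'$.
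\end{dfn}

\begin{lem}\label{lem:full}
Every finite subset of $\cS$ is contained in a full algebra.
\end{lem}
\begin{proof}
Let $W$ be a stable subspace containing the subset, and choose $F'$ for $W$ by the local monodromy theorem. Let $U$ be the $F'[\log x]$-module generated by the images of all horizontal $F$-linear maps $W\to\R'[\log x]$. It is finitely generated and contains $W$. As in Lemma~\ref{lem:sol}, it is preserved by $\partial$ and $\sigma$.

The module $U$ is also preserved by $\Gal(F'/F)$ and by $d/d(\log x)$, because these operators are $F$-linear and commute with $\partial$. Taylor's formula in $\log x$ and Galois descent give $U=W_1\otimes_FF'[\log x]$, where $W_1:=U\cap\R$. So $W_1$ is a stable subspace containing $W$. For $R:=F[W_1]$, the ring $R\otimes_FE[\log x]$ is generated over $E$ by $\log x$ and the entries of a fundamental matrix of solutions of $W$. The determinant of this matrix is a unit of $\R'[\log x]$, hence lies in $E$. Thus $R$ is full.
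\end{proof}

\begin{lem}\label{lem:geom}
Let $R$ be a full algebra, and put $X_R:=\Spec(R\otimes_F\Fb[\log x])$.
\begin{enumerate}
\item[(i)] The scheme $X_R$ is a smooth connected variety over $\Fb$. Its units are constant and its \'etale fundamental group is finite.
\item[(ii)] The ring $R$ is regular and $\Pic(R)$ is finite.
\end{enumerate}
\end{lem}
\begin{proof}
Let $G$ be the Galois group of $P:=R\otimes_FE[\log x]$, so that $X_R\cong G_{\Fb}$. Recall that $P^\times=E^\times$. Since $P$ is normal, a non-zero element of $\Frac P$ which is algebraic over $E$ is a unit of $P$. So it lies in $E$, and $G$ is connected.

Let $\chi$ be a character of $G$. The $\chi$-eigenspace of $P$ is non-zero, as one sees after tensoring with $\Fb$. A non-zero eigenvector generates a $G$-stable ideal, so it is a unit and lies in $E$. Hence $\chi=1$.

It follows that $G$ is an extension of a semisimple group by a unipotent group, so its fundamental group is finite. By Rosenlicht's theorem \cite{Ros}, a unit on a connected algebraic group is a constant multiple of a character. This proves (i).

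The regularity of $R$ follows from (i). Since the units of $R\otimes_F\Fb$ are constant, Hilbert's Theorem~90 shows that $\Pic(R)$ injects into $\Pic(R\otimes_F\Fb)$, and hence into $\Pic(G_{\Fb})$. The Picard group of a connected linear algebraic group over $\Fb$ is finite (\cite{FI}).
\end{proof}

\subsection{Quotients and greatest common divisors}

\begin{prop}\label{prop:quot}
If $R$ is full, then $\R\cap\Frac R=R$.
\end{prop}
\begin{proof}
Let $h\in\R\cap\Frac R$ be non-zero. Since $R$ is regular, we can write $hR=\mathfrak a\mathfrak b^{-1}$, where $\mathfrak a,\mathfrak b\subset R$ are invertible ideals and no prime of height one contains both. By Theorem~\ref{thm:codim}, we have $(\mathfrak a+\mathfrak b)\R=\R$. Since $\mathfrak a=h\mathfrak b\subset\mathfrak b\R$, this means that $\mathfrak b\R=\R$. By Lemma~\ref{lem:geom}~(ii), some positive power of $\mathfrak b$ is principal. Its generator lies in $\R^\times=F^\times$. Hence $\mathfrak b=R$ and $h\in R$.
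\end{proof}

A full algebra need not be factorial, so greatest common divisors must be sought in a larger ring. Let $\mathcal L$ be the group of $R$-submodules $L\subset\R$ such that $LL'=R$ for some $R$-submodule $L'\subset\R$.

\begin{prop}\label{prop:L}
If $R$ is full, then every $L\in\mathcal L$ is contained in $\cS$.
\end{prop}
\begin{proof}
Each $L\in\mathcal L$ is an invertible $R$-module. If it is free, then its generator lies in $\R^\times=F^\times$, and $L=R$. Thus $\mathcal L$ embeds in $\Pic(R)$ and is finite. Let $e$ be its order, and put $\widetilde R:=\sum_{L\in\mathcal L}L$. This is a finite $R$-algebra.

If $L\in\mathcal L$, then $R\sigma(L)\in\mathcal L$. We also have $\partial L\subset L$. Indeed, locally on $\Spec R$ the module $L$ has a generator $\ell$ such that $\ell^e$ is a unit, and $\partial\ell=\ell\cdot\partial(\ell^e)/(e\ell^e)$.

It remains to exhaust $\widetilde R$ by stable subspaces. Let $R_N$ be as in \S~\ref{sec:codim}, with $R_0:=F$. Consider the finitely generated graded $F$-algebra
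\[
A:=\bigoplus_{N\ge0}R_NT^N\subset R[T],
\]
where $T$ is an indeterminate with $\sigma T=T$ and $\partial T=0$. Then $A$ is preserved by $\sigma$ and $\partial$, and $A[T^{-1}]=R[T,T^{-1}]$. For $L\in\mathcal L$, put
\[
L_N:=\{y\in L;\ yT^N\text{ is integral over }A\},\qquad\widetilde R_N:=\sum_{L\in\mathcal L}L_N.
\]
Every $y\in L$ lies in some $L_N$, because $y^e\in R$. The integral closure of $A$ in $\Frac(\widetilde R[T])$ is a finite $A$-module. Hence so is its graded submodule $\bigoplus_N\widetilde R_NT^N$, and each $\widetilde R_N$ is finite dimensional over $F$. Clearly $\sigma(\widetilde R_N)\subset\widetilde R_N$. So it suffices to prove that $\partial L_N\subset L_N$.

Let $B$ be the normalization of $A$. By Seidenberg's theorem \cite{Sei}, a derivation of a noetherian domain containing $\mathbb{Q}$ preserves the normalization. So $\partial B\subset B$. Let $\mathfrak q$ be a prime of height one of $B$ containing $T$. Write $T=u\varpi^n$ in $B_{\mathfrak q}$, with a unit $u$, a uniformizer $\varpi$ and $n\ge1$. From $\partial T=0$ we get $\partial\varpi/\varpi=-\partial u/(nu)\in B_{\mathfrak q}$. Hence $\partial a/a\in B_{\mathfrak q}$ for every non-zero $a\in B$.

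Now let $y\in L_N$ be non-zero, and put $a:=(yT^N)^e\in B$. Then
\[
(\partial y\cdot T^N)^e=a\cdot\Bigl(\frac{\partial a}{ea}\Bigr)^e.
\]
The left side lies in $R[T]\subset B[T^{-1}]$, since $\partial y\in L$. The right side lies in $B_{\mathfrak q}$ for every $\mathfrak q$ as above. As $B$ is normal, this element lies in $B$. Therefore $\partial y\in L_N$.
\end{proof}

\subsection{Length of factorizations}

\begin{prop}\label{prop:length}
Let $R$ be full and let $f\in R$ be non-zero. Let $c$ be the order of the fundamental group of $X_R$, and $l$ the number of prime components of the divisor of $f$ on $X_R$, counted with multiplicity. If $f=f_1\cdots f_s$ with non-units $f_i\in\cS$, then $s\le cl$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:full}, there is a full algebra $R'$ containing $R$ and all the $f_i$. Choose $F'$ large enough for both algebras. After choosing a base point, we can identify $X_{R'}\to X_R$ with a surjective homomorphism $G'\to G$ of connected groups over $\Fb$. Let $H$ be the identity component of its kernel.

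The map $G'/H\to G$ is a connected finite \'etale covering, so its degree is at most $c$. The map $G'\to G'/H$ is smooth with geometrically connected fibres, so it pulls back prime divisors to prime divisors. Hence the divisor of $f$ on $X_{R'}$ has at most $cl$ components, counted with multiplicity. Each $f_i$ contributes at least one, because $f_i\notin F$ and the units on $X_{R'}$ are constant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

(i) This follows from Lemma~\ref{lem:full} and Proposition~\ref{prop:quot}.

(ii) We may assume that $f$ and $g$ are non-zero elements of a full algebra $R$. Since $R$ is regular, we have $fR+gR=\mathfrak a\mathfrak b$, where $\mathfrak a\subset R$ is invertible and $\mathfrak b\subset R$ is contained in no prime of height one. Theorem~\ref{thm:codim} gives $\mathfrak b\R=\R$. By (Z1), there is $h\in\R$ with
\[
f\R+g\R=\mathfrak a\R=h\R.
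\]
The modules $L:=\mathfrak a^{-1}h$ and $L':=\mathfrak ah^{-1}$ are contained in $\R$, and $LL'=R$. Since $h\in L$, Proposition~\ref{prop:L} shows that $h\in\cS$.

(iii) By Lemma~\ref{lem:full} and Proposition~\ref{prop:length}, every non-zero non-unit of $\cS$ is a product of irreducible elements. Let $f$ be irreducible and let $g\in\cS$. The element $h$ of (ii) divides $f$ and $g$ in $\cS$ by (i). So it is either a unit or an associate of $f$. Thus
\begin{equation}\label{eq:dich}
\text{either $f$ divides $g$ in $\cS$, or }f\R+g\R=\R.
\end{equation}
Suppose that $f$ divides $gg'$ but not $g$. Then $f$ divides $g'$ in $\R$ by (\ref{eq:dich}), and in $\cS$ by (i). Hence $f$ is prime.

(iv) An irreducible $f$ does not lie in $F$, so it has infinitely many zeros. At each of them $\partial f$ vanishes to a smaller order than $f$, so $f$ does not divide $\partial f$. Now apply (\ref{eq:dich}), first to $g=\partial f$ and then to an irreducible $g$ which is not an associate of $f$. \qed

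\begin{example}
Let $f=\log(1+x)$. Since $\partial f$ and $\sigma f-qf$ are bounded, $R=F[f]$ is full, and $X_R$ is an affine plane. Proposition~\ref{prop:length} with $c=l=1$ shows that $f$ is irreducible in $\cS$. Consequently, if a solution of any equation with a Frobenius structure vanishes at $\zeta-1$ for infinitely many $\zeta\in\mu_{p^\infty}$, then it does so for all but finitely many $\zeta$.
\end{example}

\begin{rem}
If $R$ is full, then $\R$ is flat over $R$. Indeed, by Theorem~\ref{thm:codim} every prime of $\R$ lies over a prime of $R$ whose local ring is a field or a discrete valuation ring, and $\R$ is torsion free.
\end{rem}

\section{Application: $p$-adic period maps}

Let $M$ be a free differential module of rank $n$ over $K[\![x]\!]_0$ with a Frobenius structure, and fix a basis of $M$. By Dwork's trick (\cite[\S~17.2]{pde}), there is a matrix $Y\in\mathrm{GL}_n(K\{x\})$ whose columns are horizontal sections. Let $\mathbb{X}$ be a $K$-variety with an action of $\mathrm{GL}_n$, and let $\xi\in\mathbb{X}(K[\![x]\!]_0)$. The associated \emph{period map} is
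\[
\Pi:\{\alpha\in\Kb;\ v(\alpha)>0\}\to\mathbb{X}(\Kb),\qquad\Pi(\alpha):=Y(\alpha)^{-1}\cdot\xi(\alpha).
\]
Let $X\subset\mathbb{X}_{\Kb}$ be the Zariski closure of its image.

\begin{thm}\label{thm:period}
The variety $X$ is irreducible, and the following hold.
\begin{enumerate}
\item[(i)] If $Z\subset X$ is closed of codimension at least two, then $\Pi^{-1}(Z)$ is finite.
\item[(ii)] If $\Pi$ is non-constant and has an infinite fibre, then $X$ is a rational curve.
\end{enumerate}
\end{thm}
\begin{proof}
Let $R^+\subset K\{x\}$ and $R\subset\R$ be the algebras generated by the entries of $Y$ over $K[\![x]\!]_0$ and over $F$, respectively. Since $\det Y$ is a unit of $K\{x\}$, it is a unit of $K[\![x]\!]_0$. By the proof of Lemma~\ref{lem:sol}, applied to the dual of $M$, the algebra $R$ is admissible. Moreover, $P:=R\otimes_K\Kb$ is a Picard--Vessiot ring over $E:=F\otimes_K\Kb$. Its Galois group $G\subset\mathrm{GL}_n$ acts by $Y\mapsto Yg$, and it is connected as in Lemma~\ref{lem:geom}.

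The point $Y^{-1}\cdot\xi\in\mathbb{X}(R^+)$ defines a morphism $\psi:\Spec P\to\mathbb{X}_{\Kb}$, which satisfies $\psi\circ g=g^{-1}\cdot\psi$ for $g\in G(\Kb)$. The points of the disc are Zariski dense in $\Spec(R^+\otimes_K\Kb)$, and $R^+\otimes_K\Kb\subset P$. So $X$ is the closure of the image of $\psi$. In particular, $X$ is irreducible and $G$-stable.

We claim that $\psi:\Spec P\to X$ is flat. Write $P=B'\otimes_BE$, where $B\subset E$ and $B'$ are finitely generated $\Kb$-algebras and $\psi$ factors through $\Spec B'$. The map $B'\to P$ is flat, and $\Spec B'\to X$ is flat over a dense open subset of $X$. Hence $\psi$ is flat on a non-empty open subset of $\Spec P$. The translates of this subset under $G(\Kb)$ cover $\Spec P$, which proves the claim.

(i) After adding to $Z$ its finitely many conjugates, we may assume that it is defined over $K$. Let $I^+\subset R^+$ be the ideal of its inverse image. By flatness, $I^+R$ is the unit ideal or has height at least two. By Theorem~\ref{thm:codim}, some finite set of elements of $I^+$ has only finitely many common zeros in the disc. These zeros include $\Pi^{-1}(Z)$.

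(ii) By (i), $X$ is a curve. Suppose that $G$ acts trivially on $X$. Then the inverse image under $\psi$ of a finite set of closed points is a proper closed $G$-stable subset, so it is empty. As in (i), all fibres of $\Pi$ are then finite, contrary to the assumption. Hence the connected linear algebraic group $G$ has a dense orbit on $X$. So $X$ is unirational, and therefore rational.
\end{proof}

Theorem~B is the case where $Y$ is the Wronskian matrix of $y_1,\dots,y_n$, the variety $\mathbb{X}$ is the space of row vectors with the action $g\cdot u=ug^{-1}$, and $\xi=(1,0,\dots,0)$.

\begin{rem}
Let $M$ be the de Rham cohomology of a smooth proper family with good reduction, restricted to a residue disc of the base curve, and let $\xi$ be the Hodge filtration. Then $\Pi$ is the crystalline period map. Lawrence and Venkatesh \cite{LV} bound $\dim X$ from below by means of complex monodromy, and deduce finiteness statements for points over a fixed $p$-adic field. Theorem~\ref{thm:period} treats the points of all degrees at once. The exception in (ii) does occur: the logarithm and the Gross--Hopkins period map of height two \cite{GH} have infinite fibres.
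\end{rem}

\section{Example: equations without Frobenius structures}\label{sec:ex}

In this section $K=\mathbb{Q}_p$.

\begin{prop}
There exist $f_1,f_2\in\mathbb{Q}_p\{x\}$ with bounded derivatives which are algebraically independent over $F$ and have infinitely many common zeros.
\end{prop}

The space $F+Ff_1+Ff_2$ is then a differential module with a full set of solutions in $\R$, of log-growth at most $1$. The ideal $(f_1,f_2)$ of $F[f_1,f_2]$ has height two and does not generate $\R$. So stability under $\sigma$ cannot be dropped from Theorem~\ref{thm:codim}.

\begin{proof}
Let $\mathcal B$ be the Banach space of series $\sum_{i\ge1}a_ix^i$ with finite norm $\|\sum a_ix^i\|:=\sup_i|ia_i|$. Evaluation at a point of the open disc is continuous on $\mathcal B$.

Let $Q\in x\mathbb{Q}_p[x]$ be square-free with all roots in the open disc, and let $g_1,g_2$ be polynomials divisible by $Q$. We claim that $g_1,g_2$ can be approximated arbitrarily well in $\mathcal B$ by two polynomials divisible by $Q\cdot(x^d-p)$, for a suitable $d>\deg Q$.

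Let $n$ bound the degrees of $Q,g_1,g_2$, and let $b\ge1$. Let $i\ge1$, and let $\Omega\subset\mathbb{Z}_p^\times$ be open and non-empty. There is a positive integer $s_i$ with $-i/s_i\in\Omega$. So the congruence $i+s_id\equiv0\pmod{p^{s_i+b}}$ holds for all $d$ in a non-empty open subset of $\Omega$. Doing this successively for $i=1,\dots,n$, we find an integer $d>n$ which satisfies all $n$ congruences.

Let $V$ be the span of $x,\dots,x^n$. Define a linear map $\theta:V\to\mathcal B$ by
\[
\theta(x^i):=p^{-s_i}x^{i+s_id}.
\]
Then $\theta(g)\equiv g\pmod{x^d-p}$ for $g\in V$, and $\|\theta(x^i)\|\le p^{-b}$. Let $\rho:x\mathbb{Q}_p[x]\to V$ be the remainder modulo $Q$. It is a bounded operator by Lagrange interpolation, and it does not depend on $b$. For large $b$, the operator $1-\rho\theta$ is invertible on $V$, and the polynomial
\[
(1-\theta)(1-\rho\theta)^{-1}g_j
\]
is divisible by both $Q$ and $x^d-p$. It tends to $g_j$ as $b\to\infty$. Since $x^d-p$ is irreducible of degree greater than $\deg Q$, it is prime to $Q$. This proves the claim.

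Start with $(Q,g_1,g_2)=(x,x,x^2)$ and apply the claim repeatedly, with errors smaller than $|2|$ and tending to $0$. The limits $f_1,f_2\in\mathcal B$ are linearly independent over $\mathbb{Q}_p$ and have infinitely many common zeros. By (Z1), no non-trivial $\mathbb{Q}_p$-linear combination of them lies in $F$. Their derivatives lie in $F$, so they are algebraically independent over $F$ by Ostrowski's theorem \cite{Ost}.
\end{proof}

\end{document}
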